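\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mkB}{\mathfrak{B}}
\newcommand{\var}{\operatorname{var}}

\begin{document}

\title[Cube-root bounds in Euclidean FPP]{Cube-root fluctuation and wandering bounds in Euclidean first passage percolation, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study first passage percolation on a Poisson process in $\RR^d$, $d\geq 2$, where a jump of length $\ell$ costs $\phi(\ell)$ and $\phi$ is convex with bounded slope. With no unproved hypothesis, we show that the fluctuation and wandering exponents satisfy $\chi\leq 1/3$ and $\xi\leq 2/3$ in every dimension. The bounds are uniform and carry no logarithms. Outside an event of probability $Ce^{-ct^{3/2}}$, all point-to-point passage times in a cylinder of length $r$ and radius $r^{2/3}$ are within $tr^{1/3}$ of their linear approximations. Outside an event of probability $Ce^{-cs^3}$, no geodesic with endpoints in the cylinder goes farther than $sr^{2/3}$ from its axis. For the Howard--Newman cost $\phi(\ell)=\ell^\alpha$ we obtain the same two scales up to powers of $\log r$. The proof rests on an identity which expresses the decorrelation of two passage times through the points, at most two in number, where their geodesics join or part.
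\end{abstract}

\maketitle

\tableofcontents

\section{Introduction.}

In first passage percolation (FPP) the edges of a graph carry random costs. The \emph{passage time} $T(x,y)$ is the least total cost of a path from $x$ to $y$, and a path achieving it is a \emph{geodesic}. For the usual models in $\RR^d$, $T(x,y)$ grows linearly in $r=|y-x|$, and attention centers on two smaller scales. One is the size $\sigma_r$ of the fluctuations of $T(x,y)$. The other is the distance $\Delta_r$ by which the geodesic strays from the segment $[x,y]$. They are expected to grow like powers $r^\chi$ and $r^\xi$.

Two heuristic inequalities connect these scales. A detour of width $\Delta$ adds length of order $\Delta^2/r$, which a geodesic can afford only if a fluctuation pays for it. This suggests
\begin{equation}\label{heur1}
  \Delta_r^2\lesssim r\sigma_r .
\end{equation}
Rigorous forms of \eqref{heur1} go back to Newman and Piza \cite{NP95}; see also \cite{Ch13}. Next, moving both endpoints sideways by a large multiple of $\Delta_r$ should produce an independent passage time. If passage times change no faster than a random walk as the endpoints move, it follows that
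\begin{equation}\label{heur2}
  \sigma_r^2\lesssim\Delta_r .
\end{equation}
Together the two give $\chi\leq 1/3$ and $\xi\leq 2/3$. In the plane both should be equalities, which is the classical derivation of the exponents $1/3$ and $2/3$ \cite{HHF85}. These values are theorems for exactly solvable planar last passage models \cite{BDJ99,Jo00}. There, the random walk behavior behind \eqref{heur2} can be read off from an explicit stationary measure \cite{CG06,BCS06}. No such measure is available in FPP, and \eqref{heur2} has been the missing inequality.

The known upper bounds in FPP are accordingly close to $\chi\leq 1/2$. That bound is due to Kesten \cite{Ke93} on $\ZZ^d$. Howard and Newman \cite{HN97,HN01} proved it, along with $\xi\leq 3/4$, for their isotropic Euclidean model. The variance bound was lowered from $r$ to $r/\log r$ in \cite{BKS03,DHS14} for the lattice and in \cite{BDG20} for the Euclidean model. For rotation invariant planar models, Basu, Sidoravicius and Sly proved concentration on the scale of the standard deviation \cite{BSS23}, and then a variance bound $r^{1-\epsilon}$ \cite{BSS26}. Most recently Armstrong and Bou-Rabee \cite{AB26} obtained, for rotation invariant FPP in every dimension, exponential concentration about the linear term on a scale $r^{(1-\epsilon)/2}$, for some $\epsilon>0$.

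Our starting point is the work of Alexander \cite{Al20} on isotropic random graphs. He assumes exponential concentration on some scale $\sigma_r$ growing like a power of $r$, and sets $\Delta_r=(r\sigma_r)^{1/2}$. He deduces concentration on the same scale simultaneously for well-separated pairs in an $r\times\Delta_r$ cylinder, a bound of order $\sigma_r$ on the nonrandom error, and a bound $e^{-cs^2}$ on the probability of wandering $s\Delta_r$. This leaves open which scales $\sigma_r$ are actually available. He also notes that the power $s^2$ may not be the right one.

Here we prove \eqref{heur2} for Euclidean FPP in every dimension. As a result, all three conclusions hold unconditionally with $\sigma_r=r^{1/3}$, and with $s^3$ in place of $s^2$.

Let $d\geq 2$ and let $\Pi$ be a Poisson process of unit intensity in $\RR^d$. For $x,y\in\RR^d$, a \emph{path} from $x$ to $y$ is a sequence $\Gamma=(x=p_0,p_1,\dots,p_{n+1}=y)$ in which $n\geq 0$ and $p_1,\dots,p_n$ are distinct points of $\Pi$. We identify $\Gamma$ with the polygonal curve through its vertices, and write $|\Gamma|$ for its Euclidean length. Given a cost function $\phi$, put
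\begin{equation}\label{Tdef}
  T(\Gamma)=\sum_{i=0}^n\phi(|p_{i+1}-p_i|),\qquad
  T(x,y)=\inf\{T(\Gamma):\Gamma\text{ is a path from $x$ to $y$}\}.
\end{equation}
We write $T_U(x,y)$ for the infimum over paths with $p_1,\dots,p_n\in U$. Geodesics are not assumed to be unique. Our one assumption involves a parameter $M\geq 1$.

\medskip
\noindent{\bf A1. Properties of the cost.}
The function $\phi:[0,\infty)\to[0,\infty)$ is convex and $C^1$, with $\phi(0)=\phi'(0)=0$, and
\begin{itemize}
\item[(i)] $\phi'\leq M$;
\item[(ii)] $\phi(a+b)\leq\phi(a)+\phi(b)+M$ for all $a,b\geq 0$;
\item[(iii)] $a\leq M\phi(a)+M$ for all $a\geq 0$, and $\int_{\RR^d}e^{|z|-M\phi(|z|)}\,dz\leq 1/2$.
\end{itemize}
\medskip

Conditions (i)--(iii) hold for large $M$ whenever $\phi$ is positive on $(0,\infty)$ and $L\ell-\phi(\ell)$ is bounded for some $L>0$. One example is $\phi(\ell)=\sqrt{1+\ell^2}-1$. Another is the truncated power used in \cite{HN01}: for $\alpha>1$ and $\kappa\geq 1$,
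\begin{equation}\label{trunc}
  \phi_\kappa(\ell)=\begin{cases}\ell^\alpha&\text{if }\ell\leq\kappa,\\
  \kappa^\alpha+\alpha\kappa^{\alpha-1}(\ell-\kappa)&\text{if }\ell>\kappa.\end{cases}
\end{equation}
Since $\phi_\kappa\geq\phi_1$, this satisfies A1 with $M=C(d,\alpha)\kappa^\alpha$.

In Sections \ref{secintro}--\ref{secmain}, $C_0$ denotes a constant depending only on $d$. The letters $C$ and $c$ denote positive constants depending only on $d$ and $M$, with $C$ and $1/c$ at most $C_0M^{C_0}$. Values may change from line to line.\label{secintro}

For $z\in\RR^d$ write $z=(z_1,z^*)$, and let $\mkB$ be the closed unit ball of $\RR^{d-1}$. Let $I_r$ be the segment from $0$ to $re_1$, and set
\[
  h(r)=ET(0,re_1),\qquad \mu=\lim_{r\to\infty}\frac{h(r)}{r},\qquad
  G_r(K)=[0,r]\times Kr^{2/3}\mkB .
\]
We check in Section \ref{secprelim} that $\mu$ exists and is positive. Our main result is the following.

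\begin{theorem}\label{fluct}
Suppose $d\geq 2$ and $\phi$ satisfies A1. For all $r\geq 1$, $1\leq K\leq r^{1/3}$ and $t>0$,
\begin{equation}\label{fluct1}
  P\Big(\big|T(x,y)-\mu|y-x|\big|\geq tr^{1/3}\text{ for some }x,y\in G_r(K)\Big)
  \leq CK^{2d-2}e^{-ct^{3/2}} .
\end{equation}
In particular $\var T(0,re_1)\leq Cr^{2/3}$ and $|h(r)-\mu r|\leq Cr^{1/3}$.
\end{theorem}

There is no lower bound on $|y-x|$ in \eqref{fluct1}. The choice $K=r^{1/3}$, with the Borel--Cantelli lemma along dyadic $r$, gives a rate in the shape theorem: almost surely,
\[
  \big|T(0,x)-\mu|x|\big|\leq C|x|^{1/3}(\log|x|)^{2/3}\quad\text{for all sufficiently large }|x|.
\]

\begin{theorem}\label{wander}
Suppose $d\geq 2$ and $\phi$ satisfies A1. For all $r\geq 1$, $K\geq 1$ and $2K\leq s\leq r^{1/3}$,
\[
  P\Big(\text{some geodesic with endpoints in $G_r(K)$ reaches distance $sr^{2/3}$ from $I_r$}\Big)
  \leq Ce^{-cs^3}.
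\]
\end{theorem}

The scales $r^{1/3}$ and $r^{2/3}$ are the ones predicted for $d=2$. The powers $t^{3/2}$ and $s^3$ are those of the solvable planar models, for unusually fast passage and for wandering; see \cite{BDJ99,HS20}.

The source of both theorems is the next one. It says that transverse increments are at most diffusive, however far away the starting point is.

\begin{theorem}\label{incr}
Suppose $d\geq 2$ and $\phi$ satisfies A1. For all $y\neq y'$ with $|y|=|y'|$ and all $t>0$,
\[
  P\big(|T(0,y)-T(0,y')|\geq t\big)\leq Ce^{-ct^2/|y-y'|}.
\]
\end{theorem}

The pure power $\phi(\ell)=\ell^\alpha$ does not have bounded slope. Apart from the treatment of the two endpoints, it is the model of Howard and Newman. We reach it by truncation, at the price of logarithms.

\begin{corollary}\label{HN}
Let $d\geq 2$, $\alpha>1$, and define $T$ by \eqref{Tdef} with $\phi(\ell)=\ell^\alpha$. There exist $\mu>0$ and $b<\infty$ such that, for all large $r$,
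\[
  E\big[(T(0,re_1)-\mu r)^2\big]\leq r^{2/3}(\log r)^b,
\]
and with probability at least $1-r^{-10}$ every geodesic from $0$ to $re_1$ stays within distance $r^{2/3}(\log r)^b$ of $I_r$.
\end{corollary}

\begin{remark}\label{strategy}
The proof has three parts.
\begin{itemize}
\item[(1)] We compare a passage time with the one obtained by rotating its endpoints. Rotating the endpoints is the same as rotating every Poisson point the other way, so we can integrate by parts in the position of each point. The contribution of a point vanishes unless both geodesics use it, with different neighbors. There are at most two such points. This gives Theorem \ref{incr} and a version in which both endpoints move.
\item[(2)] Given concentration on a scale $\sigma_r$, we prove uniform fluctuation bounds on that scale and wandering bounds on the scale $\Delta_r=(r\sigma_r)^{1/2}$. This is \eqref{heur1}.
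\item[(3)] From (1) and (2) we deduce concentration on the scale $\Delta_r^{1/2}$, which is \eqref{heur2}. Starting from $\sigma_r=Cr^{1/2}$ and repeating, the exponents $\frac12,\frac38,\frac{11}{32},\dots$ tend to $\frac13$ while the constants remain bounded.
\end{itemize}
The main new point is the cancellation in (1). The underlying integration by parts for Poisson processes is standard \cite{AKR98,LP18}. Part (2) adapts the chaining argument of \cite{BSS14} and \cite{Al20}. Our bound on the nonrandom error compares $h(2r)$ with $2h(r)$ using isotropy, an approach found in \cite{HN01,DW16}.
\end{remark}

\begin{remark}\label{limits}
We prove upper bounds only. For $d\geq 3$ simulations indicate that $\chi$ is strictly less than $1/3$ (see the discussion in \cite{Al20}), and we have not been able to prove this. The argument uses continuous symmetries, and a cost which depends smoothly on the positions of the points. So it does not cover the lattice, nor the particular graphs constructed in \cite{Al20}.
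\end{remark}

\section{Lengths of geodesics and existence of the time constant.}\label{secprelim}

From here through Section \ref{secmain} we assume A1. Costs are nonnegative, so erasing loops from a sequence with repeated points never increases its cost. In particular, the part of a geodesic between two of its vertices is a geodesic. The first lemma holds for any locally finite set in place of $\Pi$.

\begin{lemma}\label{determ}
For all $U\subset\RR^d$ and $x,y,x',y',z\in\RR^d$:
\begin{itemize}
\item[(i)] $0\leq T_U(x,y)\leq M|y-x|$, and $|T_U(x,y)-T_U(x',y')|\leq M(|x-x'|+|y-y'|)$;
\item[(ii)] $T(x,y)\leq T(x,z)+T(z,y)+M$;
\item[(iii)] deleting one point of $\Pi$ increases $T_U(x,y)$ by at most $M$;
\item[(iv)] if $z$ and $z'$ lie in this order on a geodesic from $x$ to $y$, not necessarily at vertices, then $T(x,z)+T(z,z')+T(z',y)\leq T(x,y)$.
\end{itemize}
\end{lemma}

\begin{proof}
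Part (i) follows from A1(i). By A1(ii), skipping one vertex of a sequence raises its cost by at most $M$, which gives (ii) and (iii). Convexity and $\phi(0)=0$ give $\phi(a)+\phi(b)\leq\phi(a+b)$. So cutting an edge in two does not raise its cost, which gives (iv).
\end{proof}

We use the Mecke equation \cite[Theorem 4.1]{LP18}. If $\eta$ is a Poisson process of unit intensity on $U$, then
\begin{equation}\label{mecke}
  E\sum_{z\in\eta}H(z,\eta\setminus\{z\})=E\int_UH(z,\eta)\,dz
\end{equation}
for measurable $H$, provided $H\geq 0$ or either side converges absolutely.

\begin{lemma}\label{length}
For all $x\in\RR^d$ and $u\geq 0$,
\[
  P\big(\text{some path $\Gamma$ starting at $x$ has }|\Gamma|\geq MT(\Gamma)+M+u\big)\leq 2e^{-u}.
\]
\end{lemma}

\begin{proof}
Remove the last edge from such a path. By A1(iii), the remaining sequence $\Gamma'=(x,p_1,\dots,p_n)$ has $|\Gamma'|-MT(\Gamma')\geq u$. By $n$ applications of \eqref{mecke} and A1(iii), the sum of $e^{|\Gamma'|-MT(\Gamma')}$ over all sequences with $n$ distinct Poisson points has mean at most $2^{-n}$. Sum over $n\geq 0$ and apply Markov's inequality.
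\end{proof}

Moving the first vertex of a path to $0$ changes its cost and its length by amounts bounded in terms of that vertex. So, almost surely, for all $x,y$ only finitely many paths from $x$ to $y$ have cost below $T(x,y)+1$, and geodesics exist. Put $\Lambda=4M^2$. By Lemmas \ref{determ}(i) and \ref{length}, for $r\geq 1$ and $|y-x|\leq r$,
\begin{equation}\label{confine}
  P\big(\text{some geodesic from $x$ to $y$ has length at least }\Lambda r\big)\leq 2e^{-\Lambda r/2}.
\end{equation}

By Lemma \ref{determ}(ii), $h+M$ is subadditive, so $\mu$ exists and
\begin{equation}\label{hlower}
  h(r)\geq\mu r-M .
\end{equation}
Lemma \ref{length} gives $r-Mh(r)-M\leq 2$, and therefore $1/M\leq\mu\leq M$. We will bound $h$ from above through the telescoping sum
\begin{equation}\label{telescope}
  h(r)-\mu r=\sum_{k\geq 0}2^{-k-1}\big(2h(2^kr)-h(2^{k+1}r)\big).
\end{equation}

Write
\[
  X(x,y)=T(x,y)-\mu|y-x|,
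\]
so that $|X(x,y)|\leq M|y-x|$. We measure random variables with the Orlicz norm
\[
  \|Y\|=\inf\{a>0:Ee^{|Y/a|^{3/2}}\leq 2\}.
\]
It satisfies $P(|Y|\geq t\|Y\|)\leq 2e^{-t^{3/2}}$. Conversely, if $P(|Y|\geq ta)\leq Ce^{-ct^{3/2}}$ for all $t$, then $\|Y\|\leq Ca$. By Jensen's inequality $\|Y-EY\|\leq\|Y-\tilde Y\|$ when $\tilde Y$ is an independent copy of $Y$.

\section{Proof of Theorem \ref{incr}.}\label{secincr}

Fix a point $o$, and let $\Theta_s$ be rotation about $o$ through the angle $s$ in the $(e_1,e_2)$ plane, leaving the other coordinates fixed. By isotropy, everything below holds equally for any other plane.

\begin{proposition}\label{key}
Let $U$ be the closed ball of radius $\rho$ about $o$, let $x,y\in U$, and put
\[
  Y_s=T_U(\Theta_sx,\Theta_sy)-T_U(x,y).
\]
Then for all $s\geq 0$ and $\lambda\in\RR$,
\begin{equation}\label{mgf}
  Ee^{\lambda Y_s}\leq\exp\big(8M^2\rho s\lambda^2\big).
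\end{equation}
\end{proposition}

\begin{proof}
Let $V(z)=\frac{d}{ds}\Theta_sz\big|_{s=0}$, so $|V|\leq\rho$ on $U$. For Lipschitz $H$ the integral $\int_UH(\Theta_sz)\,dz$ does not depend on $s$, and hence
\begin{equation}\label{divfree}
  \int_UV\cdot\nabla H\,dz=0 .
\end{equation}

For a finite set $\zeta\subset U$, let $F_s(\zeta)$ be the passage time from $\Theta_sx$ to $\Theta_sy$ using the points of $\zeta$. Put $Y_s(\zeta)=F_s(\zeta)-F_0(\zeta)$ and $\eta=\Pi\cap U$. Fix $s$, and define the gains from adding a point $z$:
\[
  f_\zeta(z)=F_s(\zeta)-F_s(\zeta\cup\{z\}),\qquad
  g_\zeta(z)=F_0(\zeta)-F_0(\zeta\cup\{z\}).
\]
By Lemma \ref{determ}(iii) both take values in $[0,M]$. A path uses at most two edges at $z$, so both are Lipschitz in $z$ with constant $2M$. In particular they are differentiable almost everywhere. By \eqref{mecke}, almost surely $f_{\eta\setminus\{z\}}$ and $g_{\eta\setminus\{z\}}$ are differentiable at $z$ for every $z\in\eta$. So we may define
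\[
  J_s=\sum_{z\in\eta}\big(f_{\eta\setminus\{z\}}\wedge g_{\eta\setminus\{z\}}\big)(z)\;
  V(z)\cdot\nabla\big(f_{\eta\setminus\{z\}}-g_{\eta\setminus\{z\}}\big)(z).
\]
We will show that
\begin{equation}\label{identity}
  \frac{d}{ds}Ee^{\lambda Y_s}=\lambda^2E\big[e^{\lambda Y_s}J_s\big]
  \qquad\text{and}\qquad |J_s|\leq 8M^2\rho\quad\text{a.s.}
\end{equation}
The function $s\mapsto Ee^{\lambda Y_s}$ is locally Lipschitz and $Y_0=0$, so this implies \eqref{mgf}.

\emph{Step 1. The derivative as a sum over points.}
We have $F_{s+a}(\eta)=F_s(\Theta_{-a}\eta)$. On configurations of $n$ points, $F_s$ is a Lipschitz function of their coordinates, and given $|\eta|=n$ those coordinates are uniformly distributed on $U^n$. So $F_s$ is almost surely differentiable at $\eta$, and the chain rule gives
\[
  \frac{d}{ds}F_s(\eta)=\sum_{z\in\eta}V(z)\cdot\nabla f_{\eta\setminus\{z\}}(z).
\]
By Lemma \ref{determ}(i), $Y_s$ is bounded and is Lipschitz in $s$ with constant $2M\rho$. So we may differentiate under the expectation. The sum above converges absolutely in mean, since its terms are bounded by $2M\rho$. Using \eqref{mecke} and $Y_s(\eta\cup\{z\})=Y_s(\eta)-f_\eta(z)+g_\eta(z)$, we get
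\begin{equation}\label{step1}
  \frac{d}{ds}Ee^{\lambda Y_s}
  =\lambda E\Big[e^{\lambda Y_s(\eta)}\int_Ue^{-\lambda(f_\eta-g_\eta)}\,V\cdot\nabla f_\eta\,dz\Big].
\end{equation}

\emph{Step 2. Removing a gradient.}
Put $u=f_\eta-g_\eta$ and $m=f_\eta\wedge g_\eta$, so that $f_\eta=m+u^+$. Almost everywhere in $U$,
\[
  e^{-\lambda u}\nabla f_\eta
  =\nabla\Big(me^{-\lambda u}+\int_0^{u^+}e^{-\lambda v}\,dv\Big)+\lambda me^{-\lambda u}\nabla u .
\]
The function in parentheses is Lipschitz, so by \eqref{divfree} it contributes nothing to \eqref{step1}. Thus
\[
  \frac{d}{ds}Ee^{\lambda Y_s}
  =\lambda^2E\int_Ue^{\lambda Y_s(\eta\cup\{z\})}\,m(z)\,V(z)\cdot\nabla u(z)\,dz .
\]
Applying \eqref{mecke} in the other direction gives the equality in \eqref{identity}.

\emph{Step 3. At most two points contribute to $J_s$.}
Let $z\in\eta$, and abbreviate $f=f_{\eta\setminus\{z\}}$ and $g=g_{\eta\setminus\{z\}}$. Suppose $f(z)>0$. Then $z$ is a vertex of every geodesic for $F_s(\eta)$. Take any one of these geodesics, and let $p,q$ be the neighbors of $z$ on it. Moving the vertex $z$ to $z'$ yields a path in the modified configuration, so
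\[
  z'\mapsto f(z')+\phi(|z'-p|)+\phi(|z'-q|)
\]
is minimized at $z'=z$. Hence
\begin{equation}\label{grad}
  \nabla f(z)=-\nabla_z\big[\phi(|z-p|)+\phi(|z-q|)\big].
\end{equation}
If $g(z)>0$, the same holds for $g$ and any geodesic for $F_0(\eta)$.

Choose geodesics $\Gamma$ for $F_s(\eta)$ and $\Gamma'$ for $F_0(\eta)$. If they have no Poisson vertex in common, then $J_s=0$. Otherwise let $z'$ and $z''$ be the first and last Poisson vertices of $\Gamma'$ which are also vertices of $\Gamma$. Replace the part of $\Gamma'$ between $z'$ and $z''$ by the part of $\Gamma$ between them, reversed if necessary. Both parts are geodesics in $\eta$, so the result $\Gamma''$ is again a geodesic for $F_0(\eta)$.

A point with $f(z)\wedge g(z)>0$ is a vertex of both $\Gamma$ and $\Gamma''$, so it belongs to their shared part. Unless it is $z'$ or $z''$, it has the same two neighbors on both paths, and then $\nabla f(z)=\nabla g(z)$ by \eqref{grad}. So only $z'$ and $z''$ can contribute to $J_s$. Each contributes at most $M\cdot\rho\cdot 4M$ in absolute value.
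\end{proof}

Next we remove the restriction to a ball.

\begin{lemma}\label{rotate}
Let $\rho\geq 1$, $0<s\leq\pi$, and let $x,y$ be within distance $\rho$ of $o$. For all $t>0$,
\[
  P\big(|T(\Theta_sx,\Theta_sy)-T(x,y)|\geq t\big)\leq Ce^{-ct^2/(\rho s)}.
\]
\end{lemma}

\begin{proof}
Let $U$ be the ball of radius $(2\Lambda+1)\rho$ about $o$. Proposition \ref{key} and Chebyshev's exponential inequality give the stated bound with $T_U$ in place of $T$. By \eqref{confine} with $r=2\rho$, both passage times agree with their restricted versions outside an event of probability $4e^{-\Lambda\rho}$.

By Lemma \ref{determ}(i) we need only consider $t\leq 2M\rho s$. For such $t$ we have $t^2/(\rho s)\leq\pi\Lambda\rho$, so the term $4e^{-\Lambda\rho}$ is absorbed in the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{incr}]
If $|y|\geq 1$, apply Lemma \ref{rotate} with $x=o=0$ and $\rho=|y|$, in a plane containing $y$ and $y'$. The angle between these points satisfies $\rho s\leq\pi|y-y'|/2$. If $|y|<1$, the probability is zero unless $t\leq M|y-y'|$. In that case $t^2/|y-y'|\leq 2M^2$ and the bound is trivial.
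\end{proof}

We record two consequences, one for the random part of $X$ and one for the nonrandom part.

\begin{lemma}\label{decouple}
In the setting of Lemma \ref{rotate}, let $S$ be a Borel set disjoint from $\Theta_sS$, and let $\tilde T$ be an independent copy of $T(x,y)$. Then
\[
  P\big(|T(x,y)-\tilde T|\geq t\big)\leq Ce^{-ct^2/(\rho s)}+4P\big(T(x,y)\neq T_S(x,y)\big).
\]
\end{lemma}

\begin{proof}
The variables $T_S(x,y)$ and $T_{\Theta_sS}(\Theta_sx,\Theta_sy)$ are independent and have the same law. Passing from $(T(x,y),\tilde T)$ to two independent copies of $T_S(x,y)$ changes a probability by at most $2P(T(x,y)\neq T_S(x,y))$. The same is true of passing from $(T_S(x,y),T_{\Theta_sS}(\Theta_sx,\Theta_sy))$ to $(T(x,y),T(\Theta_sx,\Theta_sy))$. Now apply Lemma \ref{rotate}.
\end{proof}

\begin{lemma}\label{cap}
For $r,w>0$ let $m(r,w)=\min\{T(0,z):|z|=r,\ |z-re_1|\leq w\}$. Then
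\[
  0\leq E\big[T(0,re_1)-m(r,w)\big]\leq C\sqrt w .
\]
\end{lemma}

\begin{proof}
For $j\geq 0$ choose a $2^{-j}w$-net of this spherical cap, with at most $C_02^{jd}$ points, taking $\{re_1\}$ for $j=0$. Join each point of the $(j+1)$th net to a nearest point of the $j$th. By Theorem \ref{incr} and a union bound, the largest increment of $T(0,\cdot)$ along these links has mean at most $C(2^{-j}w(j+1))^{1/2}$. Sum over $j$ and use the continuity of $T(0,\cdot)$.
\end{proof}

These lemmas already give concentration on the scale $r^{1/2}$, where our iteration will start.

\begin{lemma}\label{start}
Let $r\geq 1$, and let $\tilde T$ be an independent copy of $T(0,re_1)$. Then for all $t>0$,
\begin{equation}\label{start1}
  P\big(|T(0,re_1)-\tilde T|\geq t\big)\leq Ce^{-ct^2/r},\qquad
  2h(r)-h(2r)\leq C\sqrt r .
\end{equation}
Consequently $\|X(0,re_1)\|\leq C\sqrt r$.
\end{lemma}

\begin{proof}
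Apply Lemma \ref{decouple} with $S$ the ball of radius $\Lambda r$ about $0$, and with $o=-2\Lambda re_1$, $\rho=3\Lambda r$, $s=\pi$. By \eqref{confine} the last term there is at most $8e^{-\Lambda r/2}$. Only $t\leq Mr$ need be considered, and then $t^2/r\leq\Lambda r/2$. This proves the first inequality.

On a geodesic from $0$ to $2re_1$, let $z$ be the first point with $|z|=r$, and $z'$ the first point with $|z'-2re_1|=r$. Since $|z'|\geq r$, the point $z$ comes no later than $z'$. By Lemma \ref{determ}(iv),
\begin{equation}\label{spheres}
  T(0,2re_1)\geq T(0,z)+T(z',2re_1).
\end{equation}
So $h(2r)\geq 2Em(r,2r)$ by symmetry, and Lemma \ref{cap} gives the second inequality. The last assertion follows from \eqref{start1}, \eqref{hlower} and \eqref{telescope}.
\end{proof}

\section{Uniform bounds from a given scale of concentration.}\label{secunif}

For $A\geq 2M$ and $\chi\in[\frac13,\frac12]$, put $\sigma_r=Ar^\chi$ and $\Delta_r=(r\sigma_r)^{1/2}$. We say that $H(A,\chi)$ holds if
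\begin{equation}\label{H}
  \|X(0,re_1)\|\leq\sigma_r\quad\text{for all }r>0 .
\end{equation}
For $r\leq 1$ this is automatic, because $|X(0,re_1)|\leq Mr$. By isotropy, \eqref{H} bounds $\|X(x,y)\|$ for every pair $x,y$.

It is essential that the constants $C,c$ in this section and the next do not depend on $A$ or $\chi$. A bound of the form $Ce^{-ct^{3/2}}$ is trivial for $t\leq C$, after adjusting constants, so we may always assume $t$ is large.

We begin with pairs whose endpoints lie in two cylinders of the natural shape.

\begin{lemma}\label{twobox}
Suppose $H(A,\chi)$ holds and $\sigma_\ell\leq\ell$. Let $S=[0,\ell]\times\Delta_\ell\mkB$ and $S'=S+10\ell e_1$. Then for all $t>0$,
\[
  P\big(|X(x,y)|\geq t\sigma_\ell\text{ for some }x\in S,\ y\in S'\big)\leq Ce^{-ct^{3/2}} .
\]
\end{lemma}

\begin{proof}
Note that $\ell\geq 1$ and $\Delta_\ell\leq\ell$. Let $Z(x,y)=T(x,y)-\mu(y_1-x_1)$. By Lemma \ref{determ}(ii),
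\begin{equation}\label{Zsub}
  Z(x,y)\leq Z(x,z)+Z(z,y)+M .
\end{equation}
If $v=y-x$ has $v_1>0$, then
\begin{equation}\label{ZX}
  0\leq Z(x,y)-X(x,y)=\mu(|v|-v_1)\leq\frac{M|v^*|^2}{2v_1}.
\end{equation}

For $j\geq 0$ put $\ell_j=2^{-j}\ell$ and $w_j=2^{-2j/3}\Delta_\ell$. For $z\in S\cup S'$, let $z^j$ be the point of $\ell_j\ZZ\times w_j\ZZ^{d-1}$ with
\[
  z^j_1-z_1\in[2\ell_j,3\ell_j),\qquad z^j_i-z_i\in[0,w_j)\quad(2\leq i\leq d).
\]
Call $(z^{j+1},z^j)$ a \emph{link of level $j$}. There are at most $C_02^{jd}$ such links. The displacement $v$ of any one satisfies
\[
  \ell_j/2\leq v_1\leq 2\ell_j,\qquad |v^*|\leq\sqrt d\,w_j,\qquad |v|\leq C_02^{-2j/3}\ell .
\]
So on a link of level $j$ we have $\|X\|\leq C_02^{-2j/9}\sigma_\ell$ by \eqref{H}, and $Z-X\leq C2^{-j/3}\sigma_\ell$ by \eqref{ZX}. For large $t$, the probability that $X\geq t2^{-j/9}\sigma_\ell$ on some link of some level $j$ is at most
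\[
  \sum_{j\geq 0}C_02^{jd}\exp\big(-c\,t^{3/2}2^{j/6}\big)\leq Ce^{-ct^{3/2}} .
\]

Suppose this does not occur. Let $N$ be the least integer with $2^{-2N/3}\ell\leq 1$. Then $Z(z,z^N)\leq M|z^N-z|\leq C$, and $N\leq C_0\ell^{1/3}\leq C_0\sigma_\ell$. Put $z^+=z^0$. Applying \eqref{Zsub} along $z,z^N,\dots,z^0$ gives
\begin{equation}\label{ahead}
  Z(z,z^+)\leq Ct\sigma_\ell\quad\text{for all }z\in S\cup S' .
\end{equation}
Now reflect this construction in the hyperplane $\{z_1=11\ell/2\}$. We get points $z^-$ with $z_1-z_1^-\in[2\ell,3\ell)$ and $|(z-z^-)^*|\leq\sqrt d\,\Delta_\ell$ such that, outside another event of probability $Ce^{-ct^{3/2}}$,
\begin{equation}\label{behind}
  Z(z^-,z)\leq Ct\sigma_\ell\quad\text{for all }z\in S\cup S' .
\end{equation}

For $x\in S$ and $y\in S'$, \eqref{Zsub} gives
\begin{align*}
  Z(x,y)&\leq Z(x^+,y^-)+Z(x,x^+)+Z(y^-,y)+2M,\\
  Z(x,y)&\geq Z(x^-,y^+)-Z(x^-,x)-Z(y,y^+)-2M .
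\end{align*}
Each of the pairs $(x,y)$, $(x^+,y^-)$, $(x^-,y^+)$ has displacement $v$ with $3\ell\leq v_1\leq 17\ell$ and $|v^*|\leq C_0\Delta_\ell$. So on each of them $|Z-X|\leq C\sigma_\ell$ and $\|X\|\leq C_0\sigma_\ell$. The last two pairs take at most $C_0$ values. A union bound over these values, together with \eqref{ahead} and \eqref{behind}, completes the proof.
\end{proof}

\begin{proposition}\label{unif}
Suppose $H(A,\chi)$ holds and $\Delta_r\leq R\leq r$. Then for all $t>0$,
\[
  P\big(|X(x,y)|\geq t\sigma_r\text{ for some }x,y\in[0,r]\times R\mkB\big)
  \leq C\Big(\frac{R}{\Delta_r}\Big)^{2d-2}e^{-ct^{3/2}} .
\]
\end{proposition}

\begin{proof}
Let $Q=[0,r]\times R\mkB$. Any two distinct points $x,y\in Q$ satisfy
\begin{equation}\label{class}
  10\ell\leq|y-x|<10.1\ell
\end{equation}
for some $\ell=(1.01)^{-i}r$ with $i\geq 0$. If $\sigma_\ell>\ell$, then $|X(x,y)|\leq 11M\sigma_r$, and such pairs play no role for large $t$. So fix $\ell$ with $\sigma_\ell\leq\ell$. We cover the pairs satisfying \eqref{class} by congruent copies of the pair $(S,S')$ of Lemma \ref{twobox}.

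Fix a maximal $\delta$-separated set of unit vectors, where $\delta=\Delta_\ell/(100\ell)$. For each $\theta$ in this set, tile $\RR^d$ by boxes with side $\ell/2$ in direction $\theta$ and side $\Delta_\ell/d$ in the $d-1$ orthogonal directions.

Given $x,y$, choose $\theta$ within distance $\delta$ of $(y-x)/|y-x|$. The component of $y-x$ along $\theta$ lies in $[9.99\ell,10.1\ell]$, and its orthogonal component has length at most $0.11\Delta_\ell$. Let $\hat S$ be the copy of $S$ with axis direction $\theta$ and with the same center as the box containing $x$. Then $x\in\hat S$ and $y\in\hat S+10\ell\theta$.

We count the copies used. Since $x,y\in Q$ and $\Delta_\ell\leq R$, we have $|\theta^*|\leq R/\ell$. So at most $C_0(R/\Delta_\ell)^{d-1}$ vectors $\theta$ occur. For such a $\theta$, every box meeting $Q$ lies in $[-C_0r,C_0r]\times C_0R\mkB$. Comparing volumes, at most $C_0(r/\ell)(R/\Delta_\ell)^{d-1}$ boxes occur. As $\Delta_r/\Delta_\ell\leq r/\ell$, the number of copies is at most
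\[
  C_0(R/\Delta_r)^{2d-2}(r/\ell)^{2d-1}.
\]
Apply Lemma \ref{twobox} to each copy, noting that $t\sigma_r\geq t(r/\ell)^{1/3}\sigma_\ell$. The probability in the proposition is then at most
\[
  C(R/\Delta_r)^{2d-2}\sum_{i\geq 0}(1.01)^{(2d-1)i}\exp\big(-c\,t^{3/2}(1.01)^{i/2}\big),
\]
which for large $t$ is bounded as claimed.
\end{proof}

\begin{proposition}\label{tube}
Suppose $H(A,\chi)$ holds and $0<R\leq r$. The probability that some geodesic with both endpoints within distance $R/2$ of $I_r$ reaches distance $R$ from $I_r$ is at most $Ce^{-c(R/\Delta_r)^3}$.
\end{proposition}

\begin{proof}
We may assume $R\geq 3\Delta_r$, so that $R\geq\Delta_{3r}$. Let $x,y$ be the endpoints of such a geodesic, and let $z$ be its first point at distance $R$ from $I_r$. The $R/2$-neighborhood of $I_r$ is convex, so $z$ is at distance at least $R/2$ from the segment $[x,y]$. By elementary geometry, $|z-x|+|y-z|\geq(|y-x|^2+R^2)^{1/2}$. Since $|y-x|\leq 2r$ and $R\leq r$, this gives
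\[
  |z-x|+|y-z|-|y-x|\geq\frac{R^2}{5r}.
\]
On the other hand $T(x,z)+T(z,y)\leq T(x,y)$ by Lemma \ref{determ}(iv). So one of $|X(x,z)|$, $|X(z,y)|$, $|X(x,y)|$ is at least
\[
  \frac{\mu R^2}{15r}\geq c\Big(\frac{R}{\Delta_r}\Big)^2\sigma_{3r}.
\]
All three points lie in $[-r,2r]\times R\mkB$. By Proposition \ref{unif} with $3r$ in place of $r$, the probability is at most $C(R/\Delta_r)^{2d-2}e^{-c(R/\Delta_r)^3}$. The polynomial factor is absorbed by reducing $c$.
\end{proof}

\section{Proof of Theorems \ref{fluct} and \ref{wander}.}\label{secmain}

The following is our rigorous form of \eqref{heur2}. It covers both the random and the nonrandom part of $X$.

\begin{proposition}\label{improve}
Suppose $H(A,\chi)$ holds. Then $\|X(0,re_1)\|\leq C\Delta_r^{1/2}$ for all $r\geq 1$.
\end{proposition}

\begin{proof}
\emph{The random part.}
Let $T=T(0,re_1)$, and let $\tilde T$ be an independent copy. Given $t>0$, put $R=t^{1/2}\Delta_r^{3/4}$, so that
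\begin{equation}\label{balance}
  \frac{t^2}{R}=\Big(\frac{R}{\Delta_r}\Big)^3=\Big(\frac{t}{\Delta_r^{1/2}}\Big)^{3/2}.
\end{equation}

Suppose first that $R\leq r/2$. Let $S$ be the open $R$-neighborhood of $I_r$, and let $o=-re_1$. Then $S$ lies in the open cone with apex $o$, axis direction $e_1$ and half-angle $2R/r$. So $S$ is disjoint from $\Theta_sS$ for $s=4R/r\leq 2$. Lemma \ref{decouple} with $\rho=2r$, together with Proposition \ref{tube}, gives
\[
  P(|T-\tilde T|\geq t)\leq Ce^{-ct^2/R}+Ce^{-c(R/\Delta_r)^3}.
\]
If instead $R>r/2$, then \eqref{start1} bounds the same probability by $Ce^{-ct^2/R}$. By \eqref{balance}, in both cases it is at most $C\exp(-c(t/\Delta_r^{1/2})^{3/2})$. Hence
\begin{equation}\label{randompart}
  \|T(0,re_1)-h(r)\|\leq C\Delta_r^{1/2}\quad\text{for all }r\geq 1 .
\end{equation}

\emph{The nonrandom part.}
Let $w=C_1\Delta_{2r}$. Here $C_1\geq 1$ is a constant, of the same kind as $C$, chosen so that the bound of Proposition \ref{tube} is at most $1/4$ when the ratio $R/\Delta_r$ equals $C_1$. We claim that
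\begin{equation}\label{double}
  2h(r)-h(2r)\leq C\sqrt w .
\end{equation}
If $w>2r$ this follows from \eqref{start1}, so suppose $w\leq 2r$.

With probability at least $3/4$, the geodesics from $0$ to $2re_1$ stay within distance $w$ of $I_{2r}$. In that case the points $z,z'$ in \eqref{spheres} are within distance $2w$ of $re_1$. Therefore
\begin{equation}\label{twocaps}
  T(0,2re_1)\geq m_1+m_2,
\end{equation}
where $m_1=m(r,2w)$ and $m_2$ is the corresponding minimum for the sphere about $2re_1$. The two have the same law. By \eqref{randompart} and Lemma \ref{cap}, the variable
\[
  W=\big(T(0,2re_1)-h(2r)\big)^++\big(h(r)-m_1\big)^++\big(h(r)-m_2\big)^+
\]
has $EW\leq C\sqrt w$. With probability at least $1/4$, both \eqref{twocaps} and $W\leq 2EW$ hold. On that event $2h(r)-h(2r)\leq W\leq 2EW$, which proves \eqref{double}.

Since $\Delta_{2^kr}^{1/2}\leq 2^{3k/8}\Delta_r^{1/2}$, \eqref{double} and \eqref{telescope} give $h(r)-\mu r\leq C\Delta_r^{1/2}$. With \eqref{hlower} and \eqref{randompart} this completes the proof.
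\end{proof}

\begin{proof}[Proof of Theorems \ref{fluct} and \ref{wander}]
By Lemma \ref{start}, $H(A_0,\chi_0)$ holds with $\chi_0=1/2$ and some $A_0\leq C$. We have $\Delta_r^{1/2}=A^{1/4}r^{(1+\chi)/4}$. So Proposition \ref{improve} shows inductively that $H(A_n,\chi_n)$ holds for all $n$, where
\[
  \chi_{n+1}=\frac{1+\chi_n}{4},\qquad A_{n+1}=\max\big(2M,C_2A_n^{1/4}\big),
\]
and $C_2$ is the constant of that proposition, which does not depend on $n$. Then $\chi_n$ decreases to $1/3$, and
\[
  A_n\leq A:=\max\big(A_0,2M,C_2^{4/3}\big)\leq C\quad\text{for all }n.
\]
Letting $n\to\infty$ in \eqref{H}, with $r$ fixed, we conclude that $H(A,1/3)$ holds.

From now on $\sigma_r=Ar^{1/3}$ and $\Delta_r=A^{1/2}r^{2/3}$. If $\Delta_r\leq r$, then \eqref{fluct1} follows from Proposition \ref{unif} with $R=\max(Kr^{2/3},\Delta_r)$. If $\Delta_r>r$, then $r\leq A^{3/2}$, so $|X|\leq C$ throughout $G_r(K)$ and \eqref{fluct1} is trivial. The bounds on the variance and on $h(r)$ follow from $H(A,1/3)$. Finally, Theorem \ref{wander} is Proposition \ref{tube} with $R=sr^{2/3}$.
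\end{proof}

\section{Proof of Corollary \ref{HN}.}

In this section $T$ and $h$ refer to the cost $\ell^\alpha$, and $b$ denotes a constant depending on $d$ and $\alpha$ which may increase from line to line. Let $r$ be large and put $\kappa=\log r$. Write $T^\kappa$ and $\mu_\kappa$ for the passage time and time constant for the cost \eqref{trunc}. That cost satisfies A1 with $M\leq(\log r)^b$. So the constants $\Lambda$, $C$ and $1/c$ attached to it are all at most $(\log r)^b$.

Fix $r'\in[r,2r]$, and let $\epsilon=(1-2^{1-\alpha})/(4\alpha)$. Let $\mathcal G$ be the event that
\begin{itemize}
\item[(i)] every $T^\kappa$-geodesic from $0$ to $r'e_1$ has length less than $2\Lambda r$, and
\item[(ii)] every ball of radius $\epsilon\kappa$ centered within distance $2\Lambda r$ of $0$ contains a point of $\Pi$.
\end{itemize}
By \eqref{confine} and a union bound, $P(\mathcal G^c)$ decays faster than any power of $r$. Here we use $d\geq 2$, which makes $\kappa^d\gg\log r$.

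On $\mathcal G$, no $T^\kappa$-geodesic from $0$ to $r'e_1$ has an edge of length $\ell>\kappa$. Indeed, by convexity, cutting such an edge at distance $\kappa/2$ from one end lowers the cost by
\[
  \phi_\kappa(\ell)-\phi_\kappa(\ell-\kappa/2)-\phi_\kappa(\kappa/2)
  \geq\phi_\kappa(\kappa)-2\phi_\kappa(\kappa/2)=4\alpha\epsilon\kappa^\alpha .
\]
Moving the cut point to a Poisson point within distance $\epsilon\kappa$ raises the cost by at most $2\alpha\epsilon\kappa^\alpha$. This would give a cheaper path.

We have $\phi_\kappa(\ell)\leq\ell^\alpha$, with equality for $\ell\leq\kappa$. It follows that on $\mathcal G$, $T(0,r'e_1)=T^\kappa(0,r'e_1)$, and every $T$-geodesic from $0$ to $r'e_1$ is a $T^\kappa$-geodesic. The wandering statement now follows from Theorem \ref{wander}, with $K=1$ and $s$ a sufficiently large power of $\log r$.

Off $\mathcal G$ both passage times are at most $(2r)^\alpha$. So Theorem \ref{fluct} gives
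\begin{equation}\label{HN2}
  E\big[(T(0,r'e_1)-\mu_\kappa r')^2\big]\leq r^{2/3}(\log r)^b\quad\text{for all }r'\in[r,2r].
\end{equation}
In particular
\[
  \Big|\frac{h(r')}{r'}-\frac{h(r)}{r}\Big|\leq r^{-2/3}(\log r)^b\quad\text{for all }r'\in[r,2r].
\]
Summing over dyadic scales, $h(r)/r$ converges to a limit $\mu$, and $|h(r)-\mu r|\leq r^{1/3}(\log r)^b$. The limit is positive because $\ell^\alpha\geq\phi_1(\ell)$. Combined with the variance bound contained in \eqref{HN2}, this completes the proof. \qed

\end{document}
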